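\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cov}{\mathcal C}
\newcommand{\cN}{\mathcal N}

\begin{document}
\title{The Cover Time between Two and Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the fluctuations of the cover time of the thin torus $\Z_N^2\times\Z_h$ in the whole range $1\ll h\lesssim\log N$, which separates the planar case from the Gumbel regime. The cycle $\Z_h$ may be replaced by any connected vertex-transitive graph of bounded degree with $h$ vertices. A single formula holds throughout the range: the cover time is asymptotically a Gumbel variable, shifted by the logarithm of the mass of a Gaussian multiplicative chaos. The parameter of the chaos is given by a ratio of two mean hitting times, and it may approach the critical value. The last uncovered vertices form a Cox process directed by this chaos. The proof has three parts. The first is an inequality of Slepian type for the uncovered sets of two reversible Markov chains. The second uses it to place the walk between two auxiliary processes built from conditionally independent trees. The third is a tail estimate for these trees which stays sharp as the chaos becomes critical.
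\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The cover time $\cov$ of a finite graph $\Gamma$ is the time a simple random walk needs to visit every vertex. It is the maximum of the hitting times $H_v$, $v\in\Gamma$. Suppose that $\Gamma$ is vertex-transitive and that the walk starts from the uniform distribution, so that $\tau=\E H_v$ does not depend on $v$. If the hitting times were independent exponential variables, one would have
\begin{equation}\label{gumbel}
\PP\big[\cov/\tau-\log|\Gamma|\le x\big]\to\exp(-e^{-x}).
\end{equation}
Belius \cite{belius} proved this Gumbel law for the tori $\Z_N^d=(\Z/N\Z)^d$ with $d\ge3$. Berestycki, Hermon and Teyssier \cite{bht} found its exact domain among vertex-transitive graphs of bounded degree: it holds if and only if
\begin{equation}\label{diam}
\operatorname{Diam}(\Gamma)^2\log|\Gamma|=o(|\Gamma|).
\end{equation}

The planar torus $\Z_N^2$ lies outside this domain, and its hitting times are logarithmically correlated. Dembo, Peres, Rosen and Zeitouni \cite{dprz} obtained the leading order of the cover time. Belius and Kistler \cite{bk} for Brownian motion, and Abe \cite{abe} for the walk, showed that the centering in \eqref{gumbel} has to be lowered by $\log\log N$. Limit laws are recent. They are due to Louidor and Saglietti \cite{ls} for wired domains, to Zhou \cite{zhou} for $\Z_N^2$, and to Dembo, Rosen and Zeitouni \cite{drz} for Brownian motion on the torus. For $\Z_N^2$ the limit is a Gumbel variable shifted by the logarithm of the mass of a \emph{critical} Gaussian multiplicative chaos.

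The thin tori $\Z_N^2\times\Z_h$, $h\le N$, interpolate between the two situations. For them \eqref{diam} means $h\gg\log N$. Dembo, Ding, Miller and Peres \cite{ddmp} computed the leading order of the cover time at the threshold $h\asymp\log N$. The theorem of \cite{bht} shows that \eqref{gumbel} fails at and below the threshold, and leaves open what replaces it. To our knowledge, neither the limit law nor tightness on the scale $\tau$ was known for any sequence with $h\to\infty$ and $h=O(\log N)$.

In this paper we solve the problem for all such sequences. At the threshold a one-parameter family of laws appears, one for each \emph{subcritical} chaos. Below the threshold the law freezes at the critical one, while the centering continues to move towards its planar value.

Our argument resembles the scheme by which Arguin, Bovier and Kistler \cite{abk} identified the extremal process of branching Brownian motion. They show that its Laplace functional agrees in the limit with that of an auxiliary process, in which independent branching processes are issued from points far behind the edge. Each of these rarely reaches the edge, and the probability that it does is given by an approximation of Bramson \cite{bramson}. A walk on a torus has no branching structure and no F-KPP equation. Our main new tool is a comparison inequality which nevertheless reduces it to an auxiliary process of this kind.

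Section \ref{results} contains the statements, the main steps of the argument and a heuristic discussion. The proofs are in Section \ref{proofs}.

\section{Main result}\label{results}

Let $F_N$ be a connected vertex-transitive graph with $h=h_N$ vertices. We assume throughout that, along some sequence $N\to\infty$,
\begin{equation}\label{ass}
\deg F_N=O(1),\qquad h\to\infty,\qquad h=O(\log N).
\end{equation}
Let $\Gamma_N=\Z_N^2\times F_N$ be the Cartesian product, and write $\bar v\in\Z_N^2$ for the first coordinate of $v\in\Gamma_N$. The walk starts from the uniform distribution and crosses each adjacent edge at rate $N^2/(2\pi)$. Denote its cover time by $\cov_N$, the mean hitting time of a vertex by $\tau_N$, and the mean hitting time of a fibre $\{\bar v\}\times F_N$ by $\bar\tau_N$. Put
\begin{equation}\label{gammaN}
\gamma_N=2\sqrt{\bar\tau_N/\tau_N}\in(0,2).
\end{equation}
We shall see that $2-\gamma_N\asymp h/\log N$ and that $\gamma_N$ stays away from zero.

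Let $\T=\R^2/\Z^2$, and let $\mathfrak g$ be the zero-mean Green function of $\T$, normalised so that $\mathfrak g(\xi)+\log|\xi|$ extends continuously to $\xi=0$. For $0<\gamma<2$, let $M_\gamma$ be the multiplicative chaos with parameter $\gamma$ of the Gaussian field with covariance $\mathfrak g(\xi-\xi')$, normalised so that $\E M_\gamma$ is Lebesgue measure. Its total mass is almost surely positive and finite; see \cite{rv}.

\begin{theorem}[Main Theorem]\label{main}
Under \eqref{ass},
\[
\sup_{x\in\R}\Big|\,\PP\Big[\frac{\cov_N}{\tau_N}-\log|\Gamma_N|\le x\Big]-\E\exp\big(-e^{-x}M_{\gamma_N}(\T)\big)\Big|\longrightarrow0 .
\]
\end{theorem}

The same holds in discrete time. Indeed, the number of jumps is a Poisson process, whose fluctuations are negligible on the scale considered, and $\gamma_N$ does not depend on the unit of time.

Set $Z_\gamma=M_\gamma/(2-\gamma)$. The proof shows that, as $\gamma\uparrow2$, these measures converge in law to a measure $Z_2$ of positive and finite mass. This is the construction of critical chaos studied by Aru, Powell and Sep\'ulveda \cite{aps}.

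\begin{cor}[Thin tori]\label{thin}
Let $F_N=\Z_h$. Let $G_3=1.516\ldots$ be the expected number of visits to the origin of simple random walk on $\Z^3$, and put $c_*=\pi G_3/3$. Let $\chi$ be a standard Gumbel variable, independent of the chaos.
\begin{enumerate}
\item If $h/\log N\to a\in(0,\infty)$, then, with $\gamma=2/\sqrt{1+c_*a}$,
\[
\cov_N/\tau_N-\log(N^2h)\ \Rightarrow\ \chi+\log M_\gamma(\T).
\]
\item If $h\to\infty$ and $h/\log N\to0$, then
\[
\cov_N/\tau_N-\log(N^2h)+\log\frac{\log N}{h}\ \Rightarrow\ \chi+\log\big(c_*Z_2(\T)\big).
\]
\end{enumerate}
\end{cor}

The thickness may diverge arbitrarily slowly. We do not treat bounded $h$, which is a planar problem.

\subsection{The Laplace functional of the uncovered set}

For $x\in\R$ put
\[
t_N(x)=\tau_N\big(\log|\Gamma_N|+\log(2-\gamma_N)+x\big),\qquad
\mathcal U_N(x)=\{v\in\Gamma_N:H_v>t_N(x)\}.
\]
Theorem \ref{main} will be deduced from the next result.

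\begin{theorem}[The last uncovered vertices]\label{cox}
Assume \eqref{ass} and $\gamma_N\to\gamma\in(0,2]$. For every $x\in\R$ and every continuous $\theta:\T\to[0,1]$,
\begin{equation}\label{laplace}
\E\prod_{v\in\mathcal U_N(x)}\big(1-\theta(\bar v/N)\big)\longrightarrow\E\exp\Big(-e^{-x}\int\theta\,dZ_\gamma\Big).
\end{equation}
In particular $\sum_{v\in\mathcal U_N(x)}\delta_{\bar v/N}$ converges in law to the Cox process directed by $e^{-x}Z_\gamma$.
\end{theorem}

The functional in \eqref{laplace} is essentially monotone in the Green function. To state this, call a \emph{network} a finite connected graph with conductances $c(u,v)$ and a probability measure $\pi$ on its vertices. The associated walk starts from $\pi$ and jumps from $u$ to $v$ at rate $c(u,v)/\pi(u)$. It passes instantly through vertices of mass zero, and such passages count as visits. The Green function is the symmetric function defined by
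\begin{equation}\label{green}
\sum_wc(u,w)\big(g(u,v)-g(w,v)\big)=\1_{u=v}-\pi(u),\qquad\sum_u\pi(u)g(u,v)=0 .
\end{equation}
If $\pi>0$ and $p_s$ is the transition density with respect to $\pi$, then $g=\int_0^\infty(p_s-1)\,ds$ and $g(v,v)=\E H_v$. Given a set $W$ of vertices and weights $\theta_v\in[0,1]$, let
\[
\Psi(T)=\E\prod_{v\in W:\,H_v>T}(1-\theta_v),\qquad T\in\R .
\]

\begin{theorem}[Comparison inequality]\label{slepian}
Let $B>0$ and $0<\eps\le1$. Consider two networks, indexed by $i=0,1$, whose vertex sets both contain $W$, and such that $\max_u\sum_vg_i(u,v)^2\pi_i(v)<B^2$. Suppose that, for $u,v\in W$,
\[
g_1(u,v)>g_0(u,v)-\eps\quad(u\ne v),\qquad g_1(u,u)<g_0(u,u)-3\eps .
\]
Then there is $\kappa>0$, depending only on $B$ and $\eps$, such that for all weights and all $T,\Delta>0$,
\[
\Psi_0(T)\le\Psi_1(T+3\Delta)+\frac{4\eps(T+2\Delta)}{\Delta^2}+e^{-\kappa\Delta}.
\]
\end{theorem}

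The error does not depend on the size of $W$. The closest results we know are the comparison of mean cover times up to a constant factor by Ding, Lee and Peres \cite{dlp}, and Slepian-type lemmas for permanental vectors; see \cite{da}.

\subsection{An auxiliary network}\label{aux}

Write $g_R(w)$ for the Green function between $0$ and $w$ of $\Z_R^2$, with conductances $1/(2\pi)$ and uniform mass. We construct two networks $\mathcal A^\sigma$, $\sigma=\pm1$. The first is slightly more correlated than $\Gamma_N$ and the second slightly less.

The parameters are chosen in the following order: $\delta\in(0,1/10)$; a large constant $K=K(\delta)$; a large integer $R$ and a number $\eps=\eps_R$; and finally $N$. We write
\[
n=\log N,\qquad r=\log R,\qquad L=h^q,
\]
where $q\ge5$ is the integer of Lemma \ref{prism} below. Choose integers $k$ and $m$, with $\lceil1/\delta\rceil\le m<2\lceil1/\delta\rceil$, such that $N'=Rm2^kL$ satisfies
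\begin{equation}\label{Nprime}
N/N'\in[1+\delta,1+3\delta]\ \text{ if }\sigma=1,\qquad N/N'\in[1-\delta,1]\ \text{ if }\sigma=-1 .
\end{equation}
This is possible for large $N$, because consecutive numbers of the form $m2^k$ have ratio at most $1+\delta$. For $0\le j\le k$ put $\hat\jmath=j\wedge(k-j)$. The network has three layers.

\emph{The core} is $\Z_R^2$ with conductances $(2\pi)^{-1}(1+\sigma K/r)^{-1}$. It carries all the mass, uniformly. Its Green function is $(1+\sigma K/r)g_R$, and we call its diagonal value $V$.

\emph{The trees.} From each core vertex hang $m^2$ identical $4$-ary trees. A tree has $4^j$ vertices at level $j=0,\dots,k$, and the resistance between the core vertex and each of these is
\begin{equation}\label{sj}
s_j=\log m+j\log2+(1+\sigma)\log(1+\hat\jmath/10).
\end{equation}
The increments $s_{j+1}-s_j$ lie in $[1/2,1]$. Put $S=s_k=\log(N'/RL)$.

\emph{The stars.} From each vertex of level $k$ hangs an edge of resistance $\rho\ell$. To its end, $L^2h$ leaves are attached by edges of resistance $(1-\rho)\ell$. Here
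\begin{equation}\label{ell}
\ell=\tau_N-4\sigma\eps-V-S .
\end{equation}
We take $\rho=0$ if $\sigma=-1$, and $\rho<1$ a suitable constant if $\sigma=1$.

\begin{prop}[Embedding]\label{embed}
One can choose $K$, $\rho$ and $\eps_R\to0$ so that the following holds for large $R$ and then large $N$. There is a set $W\subset\Gamma_N$, equal to $\Gamma_N$ if $\sigma=-1$, and an injection of $W$ into the leaves of $\mathcal A^\sigma$, which is onto if $\sigma=1$. Under this identification the Green functions $g$ of $\Gamma_N$ and $g^\sigma$ of $\mathcal A^\sigma$ satisfy, on $W$,
\[
\sigma\big(g^\sigma(u,v)-g(u,v)\big)>-\eps\quad(u\neq v),\qquad\sigma\big(g^\sigma(u,u)-g(u,u)\big)=-4\eps .
\]
If $v$ hangs from the core vertex $I$, then $|\bar v/N-I/R|\le C/R$.
\end{prop}

Given the trajectory in the core, the trees are visited independently. Mark the leaves independently with probability $\theta\in[0,1]$. Let $p_N(y,\theta)$ be the probability that a given tree has a marked unvisited leaf, conditionally on the local time at its core vertex (occupation time divided by mass) being $Y_0^2/2$, where
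\begin{equation}\label{Y0}
Y_0=\sqrt{2t_N(x)}-2r+y .
\end{equation}
Define $b_\gamma(y)=(1-e^{-2(2-\gamma)y})/(2-\gamma)$ for $\gamma<2$, $b_2(y)=2y$, and
\begin{equation}\label{psi}
\psi(y)=e^{-x}R^{-2}\,b_\gamma(y)\,e^{\gamma(2r-y)-\gamma^2V/2}.
\end{equation}

\begin{prop}[The tail of one tree]\label{tail}
Suppose $\gamma_N\to\gamma\in(0,2]$, and let $x$ lie in a fixed bounded interval. There are $y_0$ and $C$, independent of $R$, such that for large $R$, as $N\to\infty$,
\[
(1-O(\delta))\,\theta\psi(y)-o(1)\le m^2p_N(y,\theta)\le(1+O(\delta))\,\theta\psi(y)+Ce^{-2y}+o(1),
\]
uniformly in $\theta\in[0,1]$ and in $y$ in compact subsets of $[y_0,\infty)$. The constant in $O(\delta)$ is absolute.
\end{prop}

\subsection{Where the formula comes from}

Follow the square root of twice the local time from the macroscopic scale down to a vertex, using resistance as the time variable. This is roughly a Brownian motion started at $\sqrt{2t_N(x)}\approx\gamma_N\tau_N$. During a time $\bar\tau_N\approx n$ the geometry is planar, and the paths branch at rate $2$. There follows a time $\tau_N-\bar\tau_N\asymp h$ in which the path enters the fibre and almost no entropy is gained. A vertex is uncovered if its path has reached zero at time $\tau_N$. The cheapest way to achieve this is a straight descent with slope $\gamma_N$. Such a path is rewarded with weight $e^{\gamma_NX}$ for a macroscopic deficit $X$, which explains the chaos.

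In the planar stage no path can descend faster than with slope $2$. A path starting at distance $y$ from this barrier drifts away from it at speed $2-\gamma_N$, and avoids it with probability $1-e^{-2(2-\gamma_N)y}$. This is the Brownian bridge factor in the form of Bramson's approximation used in \cite{abk}. If $h\asymp\log N$ it is close to one. If $h\ll\log N$ it is close to $2(2-\gamma_N)y$. The small factor $2-\gamma_N$ then changes the centering, and the factor $y$ produces the derivative martingale.

Several elements of this picture have precedents. Bovier and Hartung \cite{bh} found a continuous interpolation of logarithmic corrections for perturbed branching Brownian motion. Abe and Biskup \cite{ab} found subcritical chaos in the planar uncovered set at fractions of the cover time. The division into three layers is modelled on the treatment of Gaussian fields by Ding, Roy and Zeitouni \cite{dingroy}. Barrier estimates for cover times through the Bessel process of dimension zero were developed in \cite{bk,brz}.

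\section{Proofs}\label{proofs}

Constants $c,C$ may depend on the bounds in \eqref{ass}, on $\delta$ and on a bound for $|x|$. They never depend on $N$, $R$ or $y$. Distances on tori are denoted by $|\cdot|$.

\subsection{Technical tools}

We use the standard expansion
\[
g_N(w)=\log N-\mathfrak a(w)+f(w/N)+o(1),\quad\text{uniformly for }w\in\Z^2\cap[-N/2,N/2]^2 .
\]
Here $f$ is continuous, and $\mathfrak a$ is $\pi/2$ times the potential kernel of $\Z^2$, so that $\mathfrak a(w)-\log|w|$ converges as $|w|\to\infty$. To obtain it, split $\int(p_s-1)\,ds$ at $s=1$, lift the walk to $\Z^2$ on $[0,1]$, and apply the local central limit theorem \cite[Chapters 2 and 4]{ll}. In particular,
\begin{equation}\label{planar}
g_N(w)=\log\frac N{|w|\vee1}+O(1),\qquad g_N(w)-\mathfrak g(w/N)\to0\ \text{ as }|w|\to\infty,
\end{equation}
both uniformly in $N$. The projection of our walk is the walk on $\Z_N^2$ with Green function $g_N$. Hence $\bar\tau_N=g_N(0)=n+O(1)$. Put $\ell_N=\tau_N-\bar\tau_N$.

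\begin{lem}\label{prism}
There is an integer $q\ge5$ such that the Green function $g$ of $\Gamma_N$ has the following properties for large $N$.
\begin{enumerate}
\item $ch\le\ell_N\le Ch$, and $g(u,v)\le\tau_N-ch$ for $u\ne v$.
\item $g(u,v)=g_N(\bar u-\bar v)+o(1)$, uniformly over $|\bar u-\bar v|\ge h^4$.
\item $g(u,v)\ge n-q\log h$ if $|\bar u-\bar v|<h^4$.
\item $|\Gamma_N|^{-1}\sum_vg(u,v)^2\le C$.
\end{enumerate}
If $F_N=\Z_h$, then $\ell_N/h\to c_*$.
\end{lem}

\begin{proof}
Let $P_t$ and $P^F_t$ be the transition probabilities on $\Z_N^2$ and on $F_N$, with rate $1/(2\pi)$ per edge. The two coordinates of the walk are independent. So for $u=(\bar u,a)$ and $v=(\bar v,a')$,
\begin{equation}\label{diff}
g(u,v)-g_N(\bar u-\bar v)=\int_0^\infty P_t(\bar u,\bar v)\big(hP^F_t(a,a')-1\big)\,dt .
\end{equation}
We have $P_t\le C(1+t)^{-1}+CN^{-2}$. On a connected regular graph of bounded degree with $h$ vertices, $P_t^F(a,a)-1/h\le C(1+t)^{-1/2}$ and the spectral gap is at least $ch^{-2}$ \cite[Chapter 6]{af}. Thus
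\[
|hP_t^F(a,a')-1|\le Ch(1+t)^{-1/2}e^{-ct/h^2}.
\]
Taking $u=v$ in \eqref{diff} gives $\ell_N\le Ch$. If $F_N=\Z_h$, dominated convergence shows that $\ell_N/h$ tends to the mean time spent at the origin by the walk on $\Z^3$ with total jump rate $3/\pi$. This is $c_*$.

The conductances of $\Gamma_N$ equal $1/(2\pi h)$, and the degree is bounded. So the effective resistance $2(\tau_N-g(u,v))$ between distinct vertices is at least $ch$. The average of \eqref{diff} over $a'$ is zero, so $\ell_N$ is the average of $\tau_N-g(u,v)$ over the fibre of $u$. This proves (1).

The times $t>h^3$ contribute $o(1)$ to \eqref{diff}. If $|\bar u-\bar v|\ge h^4$, the remaining times contribute at most $h^4$ times the probability that a Poisson variable of mean $Ch^3$ is at least $h^4$. This gives (2). In general the remaining times contribute at least $-\int_0^{h^3}P_t\,dt\ge-C\log h$, which with \eqref{planar} gives (3). For (4), use (2) and \eqref{planar} for distant pairs. The other $v$ make up a fraction $O(h^8/N^2)$ of the graph and have $0\le g(u,v)\le\tau_N\le Cn$.
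\end{proof}

From \eqref{gammaN} we get the identity
\begin{equation}\label{ident}
(2-\gamma_N)\bar\tau_N=\frac{\gamma_N^2}{2+\gamma_N}\,\ell_N .
\end{equation}
Together with the lemma, it confirms that $\gamma_N\ge c$ and $2-\gamma_N\asymp h/n$.

The second tool is a variant of Bramson's estimates on curved barriers \cite{bramson}. We need it uniformly in the endpoints. For $0\le t\le S$ write
\[
\hat t=t\wedge(S-t),\qquad\beta_S(t)=\eta\big((1+\hat t)^{1/4}-1\big).
\]

\begin{lem}\label{ballot}
For every $\delta>0$ there is $\eta\in(0,1)$ such that, for all $S,y,y'>0$, the Brownian bridge $D$ from $y$ to $y'$ in time $S$ satisfies, for both signs,
\[
1-\delta\le\frac{\PP[D_t>\pm\beta_S(t)\text{ for all }t\le S]}{1-e^{-2yy'/S}}\le1+\delta .
\]
\end{lem}

\begin{proof}
The denominator is $\PP[D>0]$. Let $l$ be the linear interpolation from $y$ to $y'$. Let $\mathfrak m=-\beta_S''$, a positive measure on $(0,S)$. Direct computation gives $\int\hat t^{1/2}\,d\mathfrak m\le C\eta$ and $\int\beta_S'^2\le C\eta^2$, with absolute constants. By the Cameron--Martin formula and integration by parts, the ratio in the statement equals
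\begin{equation}\label{cm}
\E\Big[\exp\Big(\mp\int(D_t-l_t)\,\mathfrak m(dt)-\frac12\int\beta_S'^2\Big)\,\Big|\,D>0\Big].
\end{equation}
Given $D>0$, the process $D$ is a Bessel bridge of dimension three. With $s=t/S$ it has the law of $|B_t+(1-s)ye+sy'e'|$. Here $B$ is a standard bridge in $\R^3$, $e$ is a fixed unit vector, and $e'$ is an independent unit vector with density proportional to $\exp(yy'\,e\cdot e'/S)$. The variable $\zeta=yy'(1-e\cdot e')/S$ is a standard exponential conditioned to be at most $2yy'/S$. Since
\[
l_t^2-|(1-s)ye+sy'e'|^2=2s(1-s)S\zeta\le2\hat t\zeta,
\]
we get $|D_t-l_t|\le|B_t|+(2\hat t\zeta)^{1/2}$. Hence $\E[\exp(\hat t^{-1/2}|D_t-l_t|)\mid D>0]$ is bounded by an absolute constant. For small $\eta$, Jensen's inequality then gives
\[
\E\Big[\exp\Big(\int|D_t-l_t|\,\mathfrak m(dt)\Big)\,\Big|\,D>0\Big]\le e^{C\eta}.
\]
So \eqref{cm} lies between $e^{-C\eta}$ and $e^{C\eta}$.
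\end{proof}

The third tool concerns the core. Let $X^0$ be the centred Gaussian field on $\Z_R^2$ with covariance $g_R$. For $\sigma\in\{-1,0,1\}$ put $X^\sigma=(1+\sigma K/r)^{1/2}X^0$, let $V^\sigma$ be its variance, and set
\[
y_I^\sigma=2r-X^\sigma_I,\qquad
Z^\sigma_{\gamma,R}=R^{-2}\sum_Ib_\gamma(y_I^\sigma\vee0)\,e^{\gamma X^\sigma_I-\gamma^2V^\sigma/2}\,\delta_{I/R}.
\]

\begin{lem}\label{chaos}
As $R\to\infty$ with $K$ fixed, the following hold.
\begin{enumerate}
\item $\min_Iy^\sigma_I\to\infty$ and $\sum_Ie^{-2y_I^\sigma}\to0$ in probability.
\item If $\gamma<2$, then $Z^\sigma_{\gamma,R}\to Z_\gamma$ in law.
\item $Z^0_{2,R}(\T)$ converges in law to a positive finite variable, and $Z^\sigma_{2,R}-Z^0_{2,R}\to0$ in total variation, in probability.
\end{enumerate}
\end{lem}

\begin{proof}
We have $V^\sigma=V^0+\sigma K+o(1)$, and $V^0-r$ converges. For fixed $y$, a union bound gives $\PP[\min_Iy^\sigma_I\le y]=O(r^{-1/2})$. This is the first half of (1).

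For (2), we may therefore replace $b_\gamma$ by $1/(2-\gamma)$. What remains is the chaos of the field $\xi\mapsto X^\sigma_{\lfloor R\xi\rfloor}$, with the mass of each cell moved to its corner. By Shamov's theorem \cite[Theorem 25]{shamov}, chaos measures on a common Gaussian space converge under three conditions: the covariance of the field with each fixed Gaussian variable converges in measure; the covariance kernels converge in measure to that of the limit field; and the total masses are uniformly integrable. The first holds if all fields are built from the same Gaussian Fourier coefficients. The second follows from \eqref{planar}. The kernels are at most $-\log(|\xi-\xi'|\vee R^{-1})+C$. So Kahane's convexity inequality bounds the moments of the total mass of any order in $(1,4/\gamma^2)$; see \cite[Section 2]{rv}. This gives the third.

For (3) we use \cite[Theorem 1.4]{dingroy}. It states that $\sum_Iy^0_Ie^{-2y^0_I}$ converges in law to a positive random variable, under assumptions (A.0)--(A.3) of that paper. These ask for logarithmic upper bounds on variances and increments, for logarithmic covariances up to $O(1)$ away from the boundary of the box, and for convergence of the covariances at microscopic distances (after subtracting $r$) and at macroscopic distances. For $X^0$, viewed on $\{0,\dots,R-1\}^2$, they all follow from the expansion of $g_R$. Since
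\begin{equation}\label{critical}
R^{-2}e^{2X_I^\sigma-2V^\sigma}=e^{2(r-V^\sigma)}e^{-2y_I^\sigma},
\end{equation}
the first claim of (3) follows.

By Gaussian tilting, the terms of $Z^\sigma_{2,R}$ with $y^\sigma_I>r^{2/3}/2$ have expected mass $2\E[\mathcal G;\mathcal G>r^{2/3}/2]$. Here $\mathcal G$ is Gaussian with mean $2r-2V^\sigma=O(1)$ and variance $V^\sigma$, so this tends to zero. We may thus discard, from both measures, all $I$ with $y_I^0>r^{2/3}$. For the other $I$, on the event $\min y^0_I\ge0$, we have $X^\sigma_I=X^0_I+\sigma K+o(1)$ uniformly. As $\min y_I^0\to\infty$, the ratio of corresponding atoms tends to one uniformly, in probability. This proves (3). The second half of (1) follows from (3), \eqref{critical} and the first half.
\end{proof}

\subsection{The comparison inequality}

\begin{proof}[Proof of Theorem \ref{slepian}]
We may assume $\pi_0,\pi_1>0$. Indeed, perturb the masses and keep the conductances. The solution of \eqref{green} is continuous in $\pi$, so the strict hypotheses persist. The jump chain is unchanged and the holding times are proportional to the masses, so the hitting times converge jointly in law. They have no atoms in $(0,\infty)$, so the conclusion passes to the limit.

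\emph{Step 1: an exact formula.} Fix $z>0$ and a nonempty $A\subset W$. For either network let $G=\int_0^\infty e^{-zs}p_s\,ds$ and $f(u)=\E_ue^{-zH_A}$, and put
\[
e(u)=z\pi(u)f(u)+\sum_wc(u,w)\big(f(u)-f(w)\big).
\]
Then $e$ vanishes outside $A$, and $f=\sum_uG(\cdot,u)e(u)$. Therefore
\begin{equation}\label{equil}
\sum_{v\in A}G(u,v)e(v)=1\quad(u\in A),\qquad
\int_0^\infty e^{-zT}\,\PP[H_A>T]\,dT=\frac1z-\frac1{z^2}\sum_{u\in A}e(u).
\end{equation}
The first identity and the symmetry of $G$ give
\begin{equation}\label{resolvent}
\sum_{u\in A}e_0(u)-\sum_{v\in A}e_1(v)=\sum_{u,v\in A}e_0(u)\,(G_1-G_0)(u,v)\,e_1(v).
\end{equation}

Define a positive measure on pairs $(a,\mathcal R)$, consisting of a duration and a set of vertices, by
\[
\mu_u(da,d\mathcal R)=\pi(u)\,\delta_{(0,\emptyset)}+\sum_wc(u,w)\,da\;\PP_w[\text{range up to time }a\in d\mathcal R].
\]
It does not depend on $A$. For $u\in A$ we have $f(u)=1$, and so
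\begin{equation}\label{escape}
e(u)=z\int e^{-za}\,\1_{\mathcal R\cap A=\emptyset}\;\mu_u(da,d\mathcal R).
\end{equation}
Expanding the product, $\Psi(T)=\sum_{A\subset W}\PP[H_A>T]\prod_{w\in A}(-\theta_w)$. Combine this with \eqref{equil}--\eqref{escape} and invert the Laplace transform. For almost every $T\ge0$ we obtain
\begin{equation}\label{exact}
\Psi_1(T)-\Psi_0(T)=\sum_{u,v\in W}\int_{[0,T]}(p^1_{T-t}-p^0_{T-t})(u,v)\;\omega_{uv}(dt).
\end{equation}
Here $\omega_{uv}$ is the image under $(a,a')\mapsto a+a'$ of the measure $\mu^0_u(da,d\mathcal R)\,\mu_v^1(da',d\mathcal R')$, weighted by
\[
\sum_{A:\ \{u,v\}\subset A\subset U}\ \prod_{w\in A}(-\theta_w),\qquad U=W\setminus(\mathcal R\cup\mathcal R').
\]
The weight vanishes unless $u,v\in U$. In that case it equals
\[
\theta_u\theta_v\prod_{w\in U\setminus\{u,v\}}(1-\theta_w)\quad\text{if }u\ne v,\qquad
-\theta_u\prod_{w\in U\setminus\{u\}}(1-\theta_w)\quad\text{if }u=v .
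\]
Thus $\omega_{uv}\ge0$ for $u\ne v$, and $\omega_{uu}\le0$. These measures grow at most polynomially.

\emph{Step 2: smoothing in time.} In this step we make different assumptions. Put $B'=B+6$. Suppose that both spectral gaps are at least $1/B'$, that $\sum_vg_i(u,v)^2\pi_i(v)\le B'^2$ for $u\in W$, and that on $W$
\begin{equation}\label{strong}
g_1(u,v)\ge g_0(u,v)+\eps\quad(u\ne v),\qquad g_1(u,u)\le g_0(u,u)-\eps .
\end{equation}
Let $\kappa=\eps/(4B'^2)$, and let $J$ have density $\frac\kappa2e^{-\kappa|t|}$. We claim that
\begin{equation}\label{smoothed}
\E\Psi_0(T+J)\le\E\Psi_1(T+J)\qquad\text{for all }T .
\end{equation}

Let $\lambda_j$ be the nonzero eigenvalues of minus the generator of either chain, with orthonormal eigenfunctions $\varphi_j$. Since $\kappa\le\lambda_j/2$, for $u,v\in W$ we have
\[
\int_0^\infty(e^{\kappa s}-1)\,|p_s(u,v)-1|\,ds\le2\kappa\sum_j\frac{|\varphi_j(u)\varphi_j(v)|}{\lambda_j^2}\le2\kappa B'^2=\frac\eps2 .
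\]
The second inequality uses Cauchy--Schwarz and $\sum_j\varphi_j(u)^2\lambda_j^{-2}=\sum_wg(u,w)^2\pi(w)$. Let $\phi$ be the density of $T+J$. Then $|\phi(t+s)/\phi(t)-1|\le e^{\kappa s}-1$, so that
\[
\Big|\frac1{\phi(t)}\int_0^\infty\phi(t+s)\,(p_s^1-p_s^0)(u,v)\,ds-(g_1-g_0)(u,v)\Big|\le\eps .
\]
By \eqref{strong}, the integral is nonnegative for $u\ne v$ and nonpositive for $u=v$. It thus has the same sign as $\omega_{uv}$. Since $\Psi_0=\Psi_1$ on $(-\infty,0)$, integrating \eqref{exact} against $\phi$ proves \eqref{smoothed}.

\emph{Step 3: adding a constant to the Green function.} Return to the hypotheses of the theorem, and put $a=2\eps$. We modify walk $1$ by means of an independent stationary spin $\varsigma\in\{+1,-1\}$ which flips at rate $1/(2a)$. The walk runs at double speed when $\varsigma=+1$ and rests when $\varsigma=-1$. The pair is a reversible chain with masses $\pi_1(u)/2$. One checks from \eqref{green} that its Green function is
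\[
\tilde g\big((u,\varsigma),(v,\varsigma')\big)=g_1(u,v)+a\,\varsigma\varsigma'+4a\Big(\frac{\1_{u=v}}{\pi_1(u)}-1\Big)\1_{\varsigma=\varsigma'=-1}.
\]
As operators on $L^2$ of the stationary measure, the three terms have norms at most $B$, $a$ and $2a$. So the new gap is at least $1/B'$. The gap of walk $0$ is at least $1/B$, since the Hilbert--Schmidt norm of $g_0$ is at most $B$.

Identify $W$ with $W\times\{+1\}$. The corresponding rows of $\tilde g$ have squared norm at most $B^2+a^2$, and $\tilde g=g_1+2\eps$ on $W$. So Step 2 applies to walk $0$ and the new chain, whose functional we call $\tilde\Psi$. All the functionals are nondecreasing in time and take values in $[0,1]$. Hence \eqref{smoothed}, applied at $T+\Delta$, gives
\[
\Psi_0(T)\le\tilde\Psi(T+2\Delta)+\PP[|J|>\Delta]=\tilde\Psi(T+2\Delta)+e^{-\kappa\Delta}.
\]
Finally $\tilde\Psi(t)\le\E\Psi_1\big(\int_0^t(1+\varsigma_s)\,ds\big)$, and the integral has mean $t$ and variance at most $2at$. Chebyshev's inequality completes the proof.
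\end{proof}

\subsection{Embedding the auxiliary networks}

\begin{proof}[Proof of Proposition \ref{embed}]
Label the leaves by $\Z_{N'}^2\times F_N$ in the natural way. A star corresponds to a \emph{block}, that is, a square of side $L$. A vertex of level $j$ corresponds to a dyadic square of $2^{k-j}\times2^{k-j}$ blocks. A core vertex corresponds to a square of side $N'/R$.

For $1\le i\le k$ put $a_i=\delta/(4(1+\hat\imath)^2)$ if $\sigma=1$, and $a_i=0$ if $\sigma=-1$. Put $a_0=N/N'-1-\sum_{i\ge1}a_i$. By \eqref{Nprime}, $a_0\ge\delta/4$ in the first case and $-\delta\le a_0\le0$ in the second. For integers $z$ and $0\le o<L$ define
\[
\Phi(zL+o)=o+\Big\lfloor L\Big(z+\sum_{i=0}^ka_i2^i\lfloor z/2^i\rfloor\Big)\Big\rfloor .
\]
Then $\Phi(\cdot+N')=\Phi(\cdot)+N$. Applying $\Phi$ to both planar coordinates, and the identity to $F_N$, maps the leaves to $\Gamma_N$. The following properties are read off from the formula.
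\begin{itemize}
\item[(a)] A dyadic square of $2^i\times2^i$ blocks has an image of diameter at most $C2^iL$.
\item[(b)] If $\sigma=1$, two different such squares have images at distance at least $a_i2^iL$.
\item[(c)] The square belonging to $I$ is mapped to within distance $CN/R$ of $IN/R$.
\end{itemize}
For $\sigma=1$ the map is injective, and $W$ is its image. For $\sigma=-1$ it is onto, and we choose one preimage of each vertex. The last assertion of the proposition is (c).

Let $u$ and $v$ hang from the core vertices $I$ and $I'$. Since the trees carry no mass, $g^\sigma(u,v)$ equals $(1+\sigma K/r)g_R(I-I')$ plus the resistance of the common part of the paths from the core to $u$ and to $v$. On the diagonal this is $V+S+\ell=\tau_N-4\sigma\eps$, as claimed.

Let $u\ne v$. In what follows $r\ge2K$, and $O(1)$ may depend on $\delta$ but not on $K$, $R$ or $N$. Thus $V=r+\sigma K+O(1)$. For fixed $R$, \eqref{ell} gives
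\begin{equation}\label{ellN}
S=n-O(\log h),\qquad\ell=\ell_N+O(\log h)\sim\ell_N .
\end{equation}

\emph{Close pairs.} Let $\sigma=1$, and let $u,v$ belong to the same star. Then $g^\sigma(u,v)=\tau_N-4\eps-(1-\rho)\ell$. By Lemma \ref{prism}(1), this exceeds $g(u,v)$ if the constant $\rho$ is close enough to one. Now let $\sigma=-1$ and $|\bar u-\bar v|<h^4$. Then $g^\sigma(u,v)\le V+S=n-\log L-K+O(1)$. By Lemma \ref{prism}(3), this is less than $g(u,v)$ for large $K$.

All other pairs satisfy $|\bar u-\bar v|\ge h^4$; for $\sigma=1$ this follows from (b) with $i=0$. For them we may replace $g(u,v)$ by $g_N(\bar u-\bar v)$, at a cost $o(1)$.

\emph{Pairs in one tree.} Let $j$ be the last level at which $u$ and $v$ have a common ancestor. If $\sigma=1$ we now have $j<k$. Then
\[
g^\sigma(u,v)=r+j\log2+\sigma K+(1+\sigma)\log(1+\hat\jmath)+O(1).
\]
By (a) and \eqref{planar}, $g_N(\bar u-\bar v)\ge r+j\log2-O(1)$. If $\sigma=1$, then (b) with $i=k-j-1$ gives $g_N(\bar u-\bar v)\le r+j\log2+2\log(1+\hat\jmath)+O(1)$. In both cases $\sigma(g^\sigma-g)\ge K-O(1)$.

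\emph{Different trees, $|I-I'|\le\sqrt R$.} By (c), $|\bar u-\bar v|\le C(1\vee|I-I'|)N/R$. If $\sigma=1$, then (b) with $i=k$ and (c) give a lower bound of the same order. Hence $\sigma(g_R(I-I')-g_N(\bar u-\bar v))\ge-O(1)$. Since $g_R(I-I')\ge r/3$ for large $R$, we get $\sigma(g^\sigma-g)\ge K/3-O(1)$. We fix $K$ large enough for this case and the preceding ones.

\emph{Different trees, $|I-I'|>\sqrt R$.} By (c), \eqref{planar} and the continuity of $\mathfrak g+\log|\cdot|$, the difference $g_R(I-I')-g_N(\bar u-\bar v)$ tends to zero uniformly, as $N\to\infty$ and then $R\to\infty$. Also $(K/r)g_R\ge-CK/r$. So $\sigma(g^\sigma-g)>-\eps_R$ for a suitable sequence $\eps_R\to0$.
\end{proof}

\subsection{The tail of one tree}

Regard each edge as an interval whose length is its resistance. If the local time at one end of an edge of resistance $s$ is $t$, then the local time at the far end is a sum of a Poisson$(t/s)$ number of exponential variables of mean $s$. This is the transition law over time $s$ of $Y^2/2$, where $Y$ is a Bessel process of dimension zero. We may therefore run $Y$ down the tree, starting from $Y_0$, with independent continuations after each branch point. A leaf is unvisited exactly when $Y$ vanishes there.

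We need two standard facts about this process \cite[Chapter XI]{ry}. First, $\PP[Y_t=0]=e^{-Y_0^2/2t}$. Second, on paths which stay positive up to a bounded stopping time $\vartheta$, its law has density
\begin{equation}\label{bessel}
\Big(\frac{Y_0}{Y_\vartheta}\Big)^{1/2}\exp\Big(-\frac38\int_0^\vartheta\frac{dt}{Y_t^2}\Big)
\end{equation}
with respect to Wiener measure.

The leaves are at height $\Sigma=S+\ell$. Put $\hat\gamma=Y_0/\Sigma$. Let $\PP^{\rm br}$ be the law of the Brownian bridge from $Y_0$ to $0$ in time $\Sigma$. On $[0,S]$ its density with respect to Wiener measure is $(\Sigma/\ell)^{1/2}\exp(Y_0^2/2\Sigma-Y_S^2/2\ell)$. Hence, for any set $E$ of positive paths on $[0,S]$,
\begin{equation}\label{bridge}
\PP[E\mid Y_\Sigma=0]=\E^{\rm br}\Big[\Big(\frac{\hat\gamma\ell}{Y_S}\Big)^{1/2}\exp\Big(-\frac38\int_0^S\frac{dt}{Y_t^2}\Big);E\Big].
\end{equation}

\begin{proof}[Proof of Proposition \ref{tail}]
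Here $R$ is fixed, $y\ge1$ stays in a compact set, and $N$ is large in terms of both. Let $\beta=\beta_S$ be as in Lemma \ref{ballot}, and define
\[
\nu=2-\frac{\log S}{2S},\qquad\lambda(t)=Y_0-y-\nu t,\qquad D_t=Y_t-\lambda(t),\qquad\alpha=\nu-\hat\gamma .
\]
Thus $\lambda$ is the barrier, and $D$ is the distance from it, with $D_0=y$. We shall use that, for $0\le t\le S$,
\begin{equation}\label{elem}
e^{2t-\nu^2t/2}=(1+o(1))\,S^{t/S},\qquad S^{t/S}\le t+3 .
\end{equation}

\emph{Step 1: the parameters.} Put $T=t_N(x)$. We have $T/\tau_N=2\bar\tau_N-\log n+O(\log h)$. Also $\Sigma-\tau_N$ and $Y_0-\sqrt{2T}$ are bounded in $N$. Hence
\[
\hat\gamma=\gamma_N\Big(1-\frac{\log n}{4n}\Big)+O\Big(\frac{\log h}n\Big),\qquad
\nu=2\Big(1-\frac{\log n}{4n}\Big)+O\Big(\frac1n\Big).
\]
As $2-\gamma_N\asymp h/n$, it follows that $\hat\gamma\to\gamma$ and $\alpha\sim2-\gamma_N$. Note that $\lambda(S)=\hat\gamma\ell-\alpha S-y$. By \eqref{ident} and \eqref{ellN},
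\begin{equation}\label{param}
\frac{\alpha S}\ell\to\frac{\gamma^2}{2+\gamma},\qquad\frac{\lambda(S)}\ell\to\frac{2\gamma}{2+\gamma},\qquad\ell\to\infty,\qquad Y_0\le CS .
\end{equation}
Since $\beta(t)\le(S-t)/4$, we also have
\begin{equation}\label{positive}
D_t\ge-\beta(t)\quad\Longrightarrow\quad Y_t\ge c\ell+S-t .
\end{equation}

The expected number of unvisited leaves of the tree is $\mu=4^kL^2h\,e^{-Y_0^2/2\Sigma}$. Using $\Sigma=\tau_N-V-4\sigma\eps$ and $2T/\tau_N^2\to\gamma^2$, we find
\[
\frac{Y_0^2}{2\Sigma}=\frac T{\tau_N}-\gamma(2r-y)+\frac{\gamma^2}2(V+4\sigma\eps)+o(1).
\]
Since $m^24^kL^2=N'^2/R^2$, this gives, when $\eps_R\le\delta$,
\begin{equation}\label{mu}
m^2\mu\alpha=(1+O(\delta))\,e^{-x}R^{-2}e^{\gamma(2r-y)-\gamma^2V/2}.
\end{equation}
Moreover $R^{-2}e^{2\gamma r-\gamma^2V/2}\le Ce^{-(2-\gamma)^2r/2}\le C$. Consequently
\begin{equation}\label{mubound}
m^2\mu\,(1-e^{-2\alpha y})=(1+O(\delta))\,\psi(y),\qquad\mu\alpha\le Ce^{-\hat\gamma y},\qquad\psi(y)\le Cye^{-\gamma y}.
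\end{equation}

\emph{Step 2: one branch.} Under $\PP^{\rm br}$, the variable $Y_S$ is Gaussian with mean $\hat\gamma\ell$ and variance at most $\ell$, and $D_S$ has mean $y+\alpha S$. By \eqref{param}, both $Y_S/(\hat\gamma\ell)$ and $D_S/(\alpha S)$ tend to one in $L^2$. Given $D_S$, the process $D$ is a Brownian bridge on $[0,S]$. On the event $\{D>-\beta\}$, \eqref{positive} shows that the first factor in \eqref{bridge} is bounded and that the second is $1-O(1/\ell)$.

We now apply Lemma \ref{ballot}. We use that, by concavity, $(1-e^{-st})/(1-e^{-t})$ lies between $s\wedge1$ and $s\vee1$ for $s,t>0$. For any constant $z_0>0$ and $y\ge z_0/\delta$, this yields
\begin{align}
\PP[D>-\beta\text{ on }[0,S]\mid Y_\Sigma=0]&\le(1+2\delta)(1-e^{-2\alpha y}),\label{up}\\
\PP[D>z_0+\beta\text{ on }[0,S]\mid Y_\Sigma=0]&\ge(1-3\delta)(1-e^{-2\alpha y}).\label{low}
\end{align}

\emph{Step 3: the upper bound.} By \eqref{mubound} and \eqref{up}, it suffices to prove that
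\begin{equation}\label{cross}
\PP[D\text{ meets }-\beta\text{ on some branch during }[0,S]]\le Ce^{-\nu y}\big(1+y\ell^{-1/2}\big).
\end{equation}
On a given branch let $\vartheta$ be the first meeting time. Let $Q$ be the law under which $D$ is a standard Brownian motion started at $y$. Under Wiener measure for $Y$, the process $D$ has drift $\nu$, so that measure has density $\exp(\nu(D_\vartheta-y)-\nu^2\vartheta/2)$ with respect to $Q$.

Let $t$ run through $1,2,\dots,\lfloor S\rfloor$ and $S$. By \eqref{sj}, the tree has at most $Ce^{2t}$ points at height $t$. By \eqref{bessel}, \eqref{elem} and \eqref{positive}, the probability that $\vartheta\in[t-1,t]$ on some branch is at most
\begin{equation}\label{term}
C\Big(\frac S{\ell+S-t}\Big)^{1/2}S^{t/S}\,e^{-\nu y-\beta(t)}\;Q\big[\vartheta\in[t-1,t]\big].
\end{equation}
For $t\le S/2$ this is at most $C(t+3)e^{-\nu y-\beta(t)}$, and the sum of these terms is at most $Ce^{-\nu y}$.

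Let $t>S/2$, and put $d=2+(S-t)^{1/4}$. On $[0,t]$ we have $\beta_S\le\beta_t+d-2$. With probability bounded below, $D$ moves by less than one during the unit of time after $\vartheta$. If this happens and $\vartheta\in[t-1,t]$, then $D+d>-\beta_t$ on $[0,t]$ and $D_t\le1$. So Lemma \ref{ballot} gives
\[
Q\big[\vartheta\in[t-1,t]\big]\le C\int_0^{d+1}t^{-1/2}\,\frac{(y+d)y'}t\,dy'\le Cyd^3S^{-3/2}.
\]
Thus \eqref{term} is at most $Cy\ell^{-1/2}e^{-\nu y}d^3e^{-\beta(t)}$. The sum of $d^3e^{-\beta(t)}$ over these $t$ is bounded. This proves \eqref{cross}.

\emph{Step 4: the lower bound.} Let $\cN$ count the marked unvisited leaves whose branch satisfies $D>z_0+\beta$ on $[0,S]$. By \eqref{mubound} and \eqref{low}, $m^2\E\cN\ge(1-O(\delta))\theta\psi(y)$. Since $p_N\ge\E\cN-\E[\cN(\cN-1)]$, it remains to choose $z_0$, independently of $R$, so that
\begin{equation}\label{second}
\E[\cN(\cN-1)]\le(\delta+o(1))\,\E\cN .
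\end{equation}
We then take $y_0=1\vee(z_0/\delta)$.

Consider first two leaves of one star. Given $Y_S$, one of them is unvisited with probability $\exp(-Y_S^2/2\ell)$. The pair is at resistance $(1+\rho)\ell/2$ from level $k$, so both are unvisited with probability $\exp(-Y_S^2/((1+\rho)\ell))$. As $Y_S\ge c\ell$ for counted leaves, the ratio is at most $e^{-c\ell}$. These pairs contribute at most $L^2h\,e^{-c\ell}\,\E\cN=o(1)\,\E\cN$.

Next take a vertex of level $j<k$, at height $t=s_j$. Let $M_j(z)$ be the expected number of unvisited leaves below it whose branch has $D>0$ on $[t,S]$, given $D_t=z$. The subtrees of its children are conditionally independent. So the pairs in different stars contribute at most
\begin{equation}\label{pairs}
\E\cN\cdot\sum_{j<k}\ \sup_{z\ge z_0+\beta(s_j)}M_j(z).
\end{equation}
Write $\Pi_j(z)=\PP[D>0\text{ on }[t,S]\mid D_t=z,\,Y_\Sigma=0]$. With $Y_t=\lambda(t)+z$,
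\[
M_j(z)=4^{-j}\mu\,\exp\Big(\frac{Y_0^2}{2\Sigma}-\frac{Y_t^2}{2(\Sigma-t)}\Big)\,\Pi_j(z).
\]
We have $Y_t^2/(2(\Sigma-t))\ge\hat\gamma Y_t-\hat\gamma^2(\Sigma-t)/2$ and $Y_0^2/2\Sigma=\hat\gamma Y_0-\hat\gamma^2\Sigma/2$. So the exponent is at most
\[
\hat\gamma(y-z)+\hat\gamma\nu t-\hat\gamma^2t/2\le\hat\gamma(y-z)+\nu^2t/2 .
\]
By \eqref{sj}, $4^{-j}\le C(1+\hat t)^4e^{-2t}$. With \eqref{elem} and \eqref{mubound} we obtain
\begin{equation}\label{Mj}
M_j(z)\le C(1+\hat t)^4e^{-\hat\gamma z}\cdot\alpha^{-1}S^{-t/S}\,\Pi_j(z).
\end{equation}
If $t\ge S/2$, then $\alpha^{-1}S^{-t/S}=S^{\hat t/S}/(\alpha S)\le\hat t+3$.

If $t<S/2$, apply \eqref{bridge} from the starting point $(t,Y_t)$. The slope $Y_t/(\Sigma-t)$ is at most $C(1+z)$. On the event in question the first factor in \eqref{bridge} is therefore at most $C(1+z)^{1/2}$. Also $\E^{\rm br}[D_S^+]\le\E^{\rm br}[Y_S^+]\le C(1+z)\ell$. Given $D_S$, the bridge stays positive with probability at most $2zD_S^+/(S-t)$. Hence
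\[
\Pi_j(z)\le C(1+z)^3\ell/S\le C(1+z)^3\alpha .
\]

In both cases \eqref{Mj} gives $M_j(z)\le C(1+\hat t)^5e^{-cz}$. The sum in \eqref{pairs} is then at most $Ce^{-cz_0}$, which proves \eqref{second} for large $z_0$.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem \ref{cox}]
Denote the left side of \eqref{laplace} by $\Psi_N$. Let $\theta^+_I$ be the infimum, and $\theta^-_I$ the supremum, of $\theta$ over the ball of radius $C/R$ about $I/R$. Let $\Psi^\sigma$ be the functional of $\mathcal A^\sigma$ in which every leaf hanging from $I$ has weight $\theta_I^\sigma$.

We apply Theorem \ref{slepian} with $\Delta=\eps^{1/3}\tau_N$. For $\sigma=1$ the auxiliary network has index $1$, and for $\sigma=-1$ it has index $0$. The inequalities between the Green functions are those of Proposition \ref{embed}. The bound $B$ can be taken constant, by Lemma \ref{prism}(4) and \eqref{planar}. Removing vertices from $W$, or lowering weights, increases the functional. Since $t_N(x)\le C\tau_N^2$, we obtain
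\begin{equation}\label{sandwich}
\Psi^-\big(t_N(x-3\eps^{1/3})\big)-C\eps^{1/3}-o(1)\le\Psi_N\le\Psi^+\big(t_N(x+3\eps^{1/3})\big)+C\eps^{1/3}+o(1).
\end{equation}

Let $T$ be either of the two times in \eqref{sandwich}, and let $\Lambda_I$ be the local time at the core vertex $I$ at time $T$. Define $y_I=2r+\sqrt{2\Lambda_I}-\sqrt{2T}$, in accordance with \eqref{Y0}. By conditional independence,
\[
\Psi^\sigma(T)=\E\prod_I\big(1-p_N(y_I,\theta^\sigma_I)\big)^{m^2}.
\]
The core does not depend on $N$. By the central limit theorem for finite Markov chains, $((T-\Lambda_I)/\sqrt{2T})_I$ converges in law to $X^\sigma$. So $(y_I)$ converges in law to $(y^\sigma_I)$.

Let $N\to\infty$ and use Proposition \ref{tail}. By \eqref{psi}, the resulting sum $\sum_I\theta^\sigma_I\psi(y_I^\sigma)$ is $e^{-x+O(\eps^{1/3})}\sum_I\theta_I^\sigma Z^\sigma_{\gamma,R}(\{I/R\})$. Then let $R\to\infty$. By Lemma \ref{chaos}(1), the condition $\min y_I^\sigma>y_0$ holds with probability tending to one, and the terms $Ce^{-2y_I^\sigma}$ have negligible sum. By the last bound in \eqref{mubound}, the individual probabilities become uniformly small, so the product may be replaced by an exponential. The total masses are tight, so $\theta_I^\sigma$ may be replaced by $\theta(I/R)$.

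If $\gamma<2$, put $Z'=Z_\gamma$. If $\gamma=2$, let $Z'$ be any subsequential limit in law of $Z^0_{2,R}$, and let $R\to\infty$ along that subsequence. By Lemma \ref{chaos}, in both cases $Z^\sigma_{\gamma,R}\to Z'$ in law, for either sign and every $K$. Hence
\[
\E e^{-(1+O(\delta))e^{-x}\int\theta\,dZ'}\le\liminf_N\Psi_N\le\limsup_N\Psi_N\le\E e^{-(1-O(\delta))e^{-x}\int\theta\,dZ'}.
\]
Letting $\delta\to0$ proves \eqref{laplace} with $Z'$ in place of $Z_\gamma$.

The quantity $\Psi_N$ does not involve $R$. So for $\gamma=2$ all subsequential limits $Z'$ have the same Laplace functional. Thus $Z^0_{2,R}$ converges in law, and we call the limit $Z_2$. Its mass is positive and finite by Lemma \ref{chaos}(3).

It remains to check that $Z_2$ is the limit of $Z_\gamma$ as $\gamma\uparrow2$. We show more generally that
\begin{equation}\label{cont}
\gamma^{(j)}\in(0,2),\quad\gamma^{(j)}\to\gamma\in(0,2]\quad\Longrightarrow\quad Z_{\gamma^{(j)}}\to Z_\gamma\ \text{ in law}.
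\end{equation}
Fix $x$ and $\theta$, and define the bounded sequence $a^{(j)}>0$ by $\gamma^{(j)}=2(1+c_*a^{(j)})^{-1/2}$. By Lemma \ref{prism}, the thin tori with $h=\lfloor a^{(j)}\log N\rfloor$ have $\gamma_N\to\gamma^{(j)}$. Choose an increasing sequence $N_j$ such that the $j$-th of these tori, with side $N_j$, has $h\ge j$ and $|\gamma_{N_j}-\gamma^{(j)}|\le1/j$, and such that $\Psi_{N_j}$ is within $1/j$ of $\E\exp(-e^{-x}\int\theta\,dZ_{\gamma^{(j)}})$. The diagonal sequence of graphs satisfies \eqref{ass}, and its parameters converge to $\gamma$. By what we have proved, $\Psi_{N_j}\to\E\exp(-e^{-x}\int\theta\,dZ_\gamma)$. So the Laplace functionals converge, which is \eqref{cont}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{thin}]
Passing to subsequences, we may assume $\gamma_N\to\gamma\in(0,2]$. Theorem \ref{cox} with $\theta\equiv1$ gives
\[
\PP[\cov_N\le t_N(x)]\to\E\exp\big(-e^{-x}Z_\gamma(\T)\big).
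\]
By \eqref{cont}, $\E\exp(-e^{-x}Z_{\gamma_N}(\T))$ has the same limit. The limit is a continuous distribution function of $x$, so both convergences are uniform in $x$. Replacing $x$ by $x-\log(2-\gamma_N)$ gives Theorem \ref{main}.

For $F_N=\Z_h$, Lemma \ref{prism} gives $\gamma_N\to2(1+c_*a)^{-1/2}$ when $h/\log N\to a$. When $a=0$, \eqref{ident} gives in addition $2-\gamma_N\sim c_*h/\log N$. Both parts of the corollary now follow from the last display.
\end{proof}

\end{document}
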